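\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
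\numberwithin{equation}{section}

\title{Unbounded orbits in real-analytic strictly convex outer billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every large even integer $D$, the outer billiard about the oval $x^D+y^D=1$ has an orbit escaping to infinity. The same is true of every smooth oval whose curvature vanishes at a single point, up to rotational symmetry, and to a sufficiently high finite order. This answers the question of Moser and Neumann for real-analytic strictly convex tables, with explicit examples and without any genericity assumption. It also shows that algebraic tables with escaping orbits are dense among all convex bodies. Near infinity the flat point acts as a small H\"older kick on an integrable twist map. We follow a hypothetical invariant curve down to the scale at which the kick ceases to be a perturbation, and show that at this scale two of its orbits would have to cross.
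\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K\subset\R^2$ be a compact strictly convex body. Starting from $x\notin K$, follow the tangent line that leaves $K$ on a prescribed side, and continue beyond the point of tangency for the same distance. The endpoint is the image $T(x)$ of $x$ under the \emph{outer billiard map}, an area-preserving homeomorphism of $\R^2\setminus K$; see \cite{Tab95} for an introduction. The system goes back to B.~H.~Neumann \cite{Neu59}. J.~Moser \cite{Mos73,Mos78} proposed it as a model for the stability problem of celestial mechanics.

\medskip
\noindent{\bf Question (Moser, Neumann):} \emph{Can an outer billiard orbit be unbounded?}
\medskip

If $\partial K$ is smooth enough and has positive curvature, the answer is no. In that case KAM theory provides invariant curves arbitrarily far from the table (Moser \cite{Mos73}, R.~Douady \cite{Dou82}). Orbits are also bounded for quasi-rational polygons \cite{VS87,Kol89,GS92}.

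Unbounded orbits were found by R.~E.~Schwartz for irrational kites \cite{Sch07,Sch09}, and by D.~Dolgopyat and B.~Fayad for the half-disk \cite{DF09}. These tables have corners and straight sides. The strictly convex case was singled out by P.~Boyland \cite{Boy96} and by Schwartz \cite[Question 6.9]{Sch22}. Recently A.~Sorrentino \cite{Sor26} obtained escaping orbits for a residual set of centrally symmetric, strictly convex $C^1$ tables. Their radius of curvature is a purely singular measure, so none of them is $C^2$.

The theorem of Moser and Douady has two hypotheses, smoothness and positive curvature, and all these examples violate the first. Here we keep the first in its strongest form and give up the second at one point.

\medskip
\noindent{\bf Main Theorem (informal statement).} {\it One sufficiently flat point on a smooth oval produces an orbit that escapes to infinity, even if the oval is real-analytic or algebraic.}

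\subsection{Tables with a flat point}
Let $\partial K$ be a regular $C^\infty$ curve. A point of $\partial K$ is \emph{flat} if the curvature vanishes there. It has \emph{order} $D$ if the curvature vanishes to order exactly $D-2$, as it does at the origin for the graph $y=x^D$. By convexity $D$ is even.

\begin{definition}
For even $D\ge4$, let $\cO_D$ be the set of convex bodies $K$ with regular $C^\infty$ boundary whose flat points have order $D$ and form one orbit of a finite group $\cG$ of rotations preserving $K$. The group may be trivial, in which case $K$ has exactly one flat point and need not have any symmetry.
\end{definition}

Every $K\in\cO_D$ is strictly convex.

\subsection{Main Theorem}

\begin{mainthm}
There is an absolute constant $D_0$ such that the following holds for every even $D\ge D_0$ and every $K\in\cO_D$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item All invariant graphs of $T$ in $\R^2\setminus K$ \textup{(}see Section \textup{\ref{sec:map})} lie in one bounded region.
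\item There is $x\in\R^2\setminus K$ such that $|T^nx|\to\infty$ as $n\to+\infty$.
\end{enumerate}
\end{mainthm}

\begin{corollary}\label{cor:main}
For every even $D\ge D_0$, the outer billiard about $\{x^D+y^D\le1\}$ has an orbit escaping to infinity. Moreover, every convex body is a Hausdorff limit of strictly convex tables that are bounded by real-analytic algebraic ovals and have an escaping orbit.
\end{corollary}

\begin{remark}
{\bf (i)} We know of no earlier real-analytic table with an unbounded orbit, and of no explicit strictly convex one.

\noindent{\bf (ii)} For inner billiards, J.~Mather \cite{Mat82} proved that a flat point excludes all caustics, and A.~Hubacher \cite{Hub87} proved that a jump of the curvature excludes those near the boundary. Boyland \cite{Boy96} obtained outer analogues near the \emph{table}, when the \emph{radius} of curvature vanishes or jumps. These obstructions are local. Ours cannot be, because an outer billiard can have an invariant curve whatever the local behaviour of the radius of curvature \cite[Remark 4.3.1]{Boy96}.

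\noindent{\bf (iii)} We have not computed $D_0$. The proof does not cover small orders, such as the quartic $x^4+y^4=1$, or several flat points unrelated by symmetry.
\end{remark}

\subsection{Strategy of the proof}
Put $\beta:=1/(D-1)$.

\medskip
\noindent{\bf $\bullet$ Step 1 (Reduction to a kicked equation):} An invariant graph at distance $1/\varepsilon$ from the table yields a circle homeomorphism $g$ with $g+g^{-1}-2\,\id\approx\delta\varphi$. Here $\delta\asymp\varepsilon^\beta$, and $\varphi$ is periodic with one singularity, of type $\sgn(x)|x|^\beta$.

\medskip
\noindent{\bf $\bullet$ Step 2 (A priori bounds):} The kick is small, but it gains strength at small scales. We define a critical scale $r$ at which it becomes effective. An induction along the continued fraction of the rotation number controls the geometry of $g$ down to that scale. The estimates are uniform over all rotation numbers, rational ones included.

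\medskip
\noindent{\bf $\bullet$ Step 3 (No refocusing):} Below the critical scale the singularity spreads the orbits into a fan, as a side of a polygon would. Recurrence forces the fan to close up again, and we show that the logarithmic tail of the kick prevents this.

\medskip
\noindent{\bf $\bullet$ Step 4 (Escaping orbits):} We conclude with Mather's theorem on regions of instability \cite{Mat91}, in the topological form due to P.~Le Calvez \cite{LC23}.

\medskip
Step 4 follows \cite{Sor26}. The symmetrization of invariant graphs also comes from that paper, and Step 3 was suggested by its half-turn mechanism. The use of non-crossing orbits as an obstruction goes back to \cite{Mat82,Hub87}. Lemma \ref{lem:virial} is a Riccati argument in the tradition of E.~Hopf, and Step 2 borrows the Denjoy-type arguments of \cite{Her79,Yoc84}.

\subsection{Organization of the article}
\begin{itemize}
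\item In {\bf Section \ref{sec:setting}} we fix the setting and state the reduction and the non-existence theorem for the kicked equation.
\item In {\bf Section \ref{sec:strips}} we develop estimates for strips of orbits.
\item In {\bf Section \ref{sec:apriori}} we prove the a priori bounds.
\item In {\bf Section \ref{sec:fan}} we prove the non-existence theorem, after a heuristic explanation.
\item In {\bf Section \ref{sec:escape}} we deduce the Main Theorem and Corollary \ref{cor:main}.
\item In {\bf Appendix \ref{app:reduction}} we prove the reduction.
\end{itemize}

\section{Setting and some background material}\label{sec:setting}

\noindent{\bf Notation.} We write $\|x\|:=\dist(x,\Z)$. For an interval $J$, its length is $|J|$ and $d(J):=\dist(J,\Z)$. We put $I_\rho:=[-\rho,\rho]$, $\bn(\theta):=(\cos\theta,\sin\theta)$ and $\bt:=\bn'$.

\subsection{The outer billiard map}\label{sec:map}
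Let $h$ be the support function of $K\in\cO_D$, with the origin at an interior point fixed by $\cG$. The boundary point with outer normal $\bn(\vartheta)$ is $p(\vartheta)=h(\vartheta)\bn(\vartheta)+h'(\vartheta)\bt(\vartheta)$. Each exterior point is uniquely of the form $p(\vartheta)+s\,\bt(\vartheta)$ with $s>0$, and $T$ sends it to $p(\vartheta)-s\,\bt(\vartheta)$. In these coordinates
\[
T(\vartheta,s)=(\vartheta-\pi+d,\ s^+),\qquad d=d(\vartheta,s)\in(0,\pi).
\]
Uniformly in $\vartheta$, we have $(d,s^+)\to(\pi,0)$ as $s\to0$, and $(d,s^+)\to(0,\infty)$ as $s\to\infty$. Hence $T$ extends to a homeomorphism, isotopic to the identity, of the closed annulus $\A:=(\R/2\pi\Z)\times[0,\infty]$. We denote its boundary circles by $C_0$ and $C_\infty$.

When a point moves out along a tangent ray, the other tangent line through it turns strictly monotonically. So $T$ has the \emph{twist property}: along each vertical segment, the lifted angular coordinates of $T$ and of $T^{-1}$ are strictly monotone, in opposite senses.

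An \emph{invariant graph} is a $T$-invariant graph of a continuous function $\R/2\pi\Z\to[0,\infty]$.

\subsection{The kicked equation}

\begin{definition}
Let $0<\beta\le1/100$. A \emph{$\beta$-kick} is a continuous $1$-periodic function $\varphi$, of class $C^3$ off $\Z$, such that
\begin{gather}
|\varphi'(x)|\le10\bigl(1+\beta\|x\|^{\beta-1}\bigr),\qquad |\varphi'''(x)|\le10\beta\|x\|^{\beta-3},\label{eq:kick1}\\
\tfrac12\beta|x|^{\beta-1}\le\varphi'(x)\le2\beta|x|^{\beta-1}\quad\text{for }0<|x|\le\beta^2.\label{eq:kick2}
\end{gather}
\end{definition}

We consider increasing homeomorphisms $g$ of $\R$ satisfying
\begin{equation}\label{eq:g}
g(x+1)=g(x)+1,\qquad \bigl|g(x)+g^{-1}(x)-2x-\delta\varphi(x)\bigr|\le\delta^{20}\qquad(x\in\R).
\end{equation}
Without the error term, this is the equation for invariant circles of the standard-like map with kick $\delta\varphi$.

\begin{proposition}\label{prop:reduction}
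Let $K\in\cO_D$ with $\beta=1/(D-1)\le1/100$. Suppose that no region $\{s\le s_0\}$, $s_0<\infty$, contains all the invariant graphs other than $C_\infty$. Then, for arbitrarily small $\delta>0$, there are a $\beta$-kick $\varphi$ and an increasing homeomorphism $g$ satisfying \eqref{eq:g}.
\end{proposition}

\begin{theorem}[{\bf Non-existence Theorem}]\label{thm:kick}
There is $\beta_0>0$ such that, if $\beta\le\beta_0$, $0<\delta\le\beta^{100}$ and $\varphi$ is a $\beta$-kick, then no increasing homeomorphism satisfies \eqref{eq:g}.
\end{theorem}

\begin{remark}
A singularity alone is no obstruction. If $g^{-1}$ is an analytic critical circle map, then $g+g^{-1}-2\,\id$ has a power singularity at the critical value. The piecewise linear standard map also has invariant circles \cite{Bul86}. This is why the proof has to carry the smallness of $\delta$ through all scales.
\end{remark}

\section{Strips of orbits}\label{sec:strips}

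In Sections \ref{sec:strips}--\ref{sec:fan} we assume that $g$ satisfies \eqref{eq:g}, with $\beta$ small and $\delta\le\beta^{100}$, and we seek a contradiction. The constants $c,C$, and those implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, never depend on $\beta,\delta,\varphi$ or $g$. We put
\[
f:=g+g^{-1}-2\,\id=\delta\varphi+O(\delta^{20}),\qquad E(\rho):=\delta\rho^{1+\beta}.
\]
By \eqref{eq:kick1}, the variation of $\varphi$ on an interval of length $l\lesssim1$ is $O(l^\beta)$.

\subsection{Leaves, strips and resistance}
A \emph{leaf} is a continuous function $x(t)$, affine between consecutive integers, with $x(k+1)=g(x(k))$ for $k\in\Z$. We identify it with the point $x(0)$. Leaves fill the $(t,x)$-plane and never cross. The slope of a leaf jumps by $f(x(k))$ at time $k$. For integers $k,p$, the \emph{translate} $x(\cdot+k)-p$ is again a leaf. The \emph{strip} of an interval $J$ is the family $J_t:=\{x(t):x\in J\}$.

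Fix a strip, bounded by leaves $x^0<x^1$, and put $w:=x^1-x^0$. We describe time, and the position of any leaf $x$ inside or outside the strip, by
\[
\dd R=\frac{\dd t}{w(t)^2},\qquad \tau=\frac{x-x^0}{w}.
\]
A \emph{window} is an interval of time, and its \emph{resistance} is its length in the variable $R$. A thinner strip has larger resistance.

The velocity $\tau_R=(\dot x-\dot x^0)w-(x-x^0)\dot w$ is constant between integer times. At time $k$ it jumps by
\[
w\bigl[f(x)-(1-\tau)f(x^0)-\tau f(x^1)\bigr]=\sigma_kQ(\tau)+e_k(\tau),\qquad Q(\tau):=\tau(\tau-1).
\]
Here $e_k(\tau):=w\,(f-\Pi_kf)(x)$, where $\Pi_kf$ is the quadratic polynomial that has the same endpoint values and the same mean as $f$ on $J_k$. We put $\chi(J_k):=\sup_{[0,1]}|e_k|$.

Let $v(R,\tau)$ be the velocity of the leaf through $(R,\tau)$, and define
\[
M:=-6\int_0^1v\dd\tau,\qquad b:=\int_0^1v\,\bigl(\tau-\tfrac12\bigr)\dd\tau .
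\]
At time $k$, $M$ jumps by $\sigma_k$. Since $Q$ is symmetric about $\frac12$, the jump of $b$ is at most $\chi(J_k)$ in absolute value.

\begin{lemma}\label{lem:virial}
The function $M$ is constant between integer times. Let $t_0<t_1\le t_2<t_3$. Let $R_-$ and $R_+$ be the resistances of $(t_0,t_1)$ and $(t_2,t_3)$, and let $X:=\sum_{t_0<k<t_3}\chi(J_k)$. Then
\[
b(t_2)\le X+\frac1{6R_+},\qquad b(t_1)\ge-X-\frac1{6R_-},\qquad \int_{t_1}^{t_2}M^2\dd R\lesssim X+\frac1{R_-}+\frac1{R_+}.
\]
The first bound involves only times $k\ge t_2$, and the second only times $k\le t_1$.
\end{lemma}

\begin{proof}
Between integer times the leaves move by $\tau=\tau_0+Rv(\tau_0)$. The function $v$ is continuous, vanishes at $0$ and $1$, and has bounded variation because the leaves do not cross. Substituting $\dd\tau=\dd\tau_0+R\dd v$ and integrating by parts, we find that $\int v\dd\tau$ and $\int v^2\dd\tau$ are constant, and that $b_R=\frac12\int v^2\dd\tau$. By Cauchy--Schwarz,
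\[
b_R\ge6b^2\qquad\text{and}\qquad M^2\le72\,b_R.
\]
For $t\ge t_2$ let $\tilde b(t):=b(t_2)-X+\int_{t_2}^tb_R\dd R$, so that $\tilde b\le b$. If $\tilde b(t_2)>0$, then $\tilde b_R\ge6\tilde b^2$, which forces $R_+\le1/(6\tilde b(t_2))$. This is the first bound, and the second is symmetric. The third follows from $\int_{t_1}^{t_2}b_R\dd R\le b(t_2)-b(t_1)+X$.
\end{proof}

\subsection{Almost free motion}
The coefficients $\sigma_k$ need not be summable with a useful bound. We remove them by using the \emph{momentum} $P:=\tau_R-MQ(\tau)$ of a leaf. It satisfies
\begin{equation}\label{eq:system}
\tau_R=P+MQ(\tau),\qquad P_R=-MQ'(\tau)\,\tau_R,\qquad P(k^+)-P(k^-)=e_k(\tau).
\end{equation}
Sums over a window will run over its interior integer times.

\begin{lemma}\label{lem:affine}
Fix $\Lambda\ge1$, and let $\mu$ be small in terms of $\Lambda$. Consider a window of resistance $\ell$ on which $\ell\int M^2\dd R\le\mu^2$. The subscript $0$ denotes values, possibly one-sided, at any chosen time of the window. The constants depend on $\Lambda$.
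\begin{enumerate}[label=\textup{(\alph*)}]
\item If a leaf satisfies $|\tau|\le\Lambda$ and $\ell\sum|e_k(\tau)|\le\mu$, then
\[
|P|\lesssim1/\ell,\qquad P=P_0+O(\mu/\ell),\qquad \tau=\tau_0+P_0(R-R_0)+O(\mu).
\]
\item For two such leaves, put $\xi:=\tau'-\tau\ge0$, $\xi^*:=\sup\xi$ and $\zeta:=P'-P$. If $\ell\sum|e_k(\tau')-e_k(\tau)|\le\mu\xi^*+\epsilon$, then
\[
\xi=\xi_0+\zeta_0(R-R_0)+O(\mu\xi^*+\epsilon).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $\int|M|\dd R\le\mu$.

(a) By \eqref{eq:system}, $\osc P\lesssim\mu\sup|P|+\mu/\ell$ and $|\int P\dd R|\lesssim1$. Hence $\sup|P|\lesssim1/\ell$, and the rest follows. We also get $\int\tau_R^2\dd R\lesssim1/\ell$.

(b) Subtracting the two systems gives
\[
\xi_R=\zeta+M(\tau+\tau'-1)\xi,\qquad \zeta_R=-M\bigl(Q'(\tau')\xi_R+2\xi\tau_R\bigr).
\]
Therefore $\osc\zeta\lesssim\mu\sup|\zeta|+(\mu\xi^*+\epsilon)/\ell$ and $|\int\zeta\dd R|\lesssim\xi^*$. It follows that $\sup|\zeta|\lesssim(\xi^*+\epsilon)/\ell$, and then that $\osc\zeta\lesssim(\mu\xi^*+\epsilon)/\ell$.
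\end{proof}

A positive affine function varies little in the middle of its domain. This gives a Harnack inequality.

\begin{corollary}\label{cor:harnack}
There is $\mu_1>0$ with the following property. Let two leaves of the strip satisfy the hypotheses of Lemma \textup{\ref{lem:affine}(a)} with $\mu=\mu_1$ on a window $|R|\le\ell$, and let $\bar\xi\ge\xi(0)$. Suppose that
\[
\ell\sum|e_k(\tau')-e_k(\tau)|\le\mu_1\bar\xi
\]
on every window $|R|\le\ell'\le\ell$ on which $\xi\le3\bar\xi$. Then $|\xi-\xi(0)|\le\bar\xi/20$ for $|R|\le\ell/100$.
\end{corollary}

\begin{proof}
Take $\ell'$ maximal. On $|R|\le\ell'$, the function $\xi$ is within $O(\mu_1\bar\xi)$ of $\xi(0)+\zeta_0R$. Positivity at both ends gives $|\zeta_0|\ell'\le(1+O(\mu_1))\bar\xi$. So $\xi<3\bar\xi$ on this window, whence $\ell'=\ell$, and the claim follows.
\end{proof}

\subsection{Summing the kicks}
Let $x,x'$ be points at time $k$, with coordinates $|\tau|,|\tau'|\le\Lambda$. From the definition of $e_k$,
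\begin{equation}\label{eq:near}
|e_k(\tau')-e_k(\tau)|\lesssim|J_k|\,|f(x')-f(x)|+|\tau'-\tau|\,|J_k|\osc_{J_k}f .
\end{equation}
If $J_k$, $x$ and $x'$ lie in an interval $J'$ with $d(J')>0$, then Taylor's formula and \eqref{eq:kick1} give
\begin{equation}\label{eq:far}
|e_k(\tau')-e_k(\tau)|\lesssim|\tau'-\tau|\,\beta\delta\,d(J')^{\beta-3}|J_k|^4+\delta^{20}|J_k|.
\end{equation}
Since $e_k(0)=0$, these inequalities also bound $|e_k(\tau)|$. We call the time $k$ \emph{far} if $d(J_k)\ge2\Lambda|J_k|$, and \emph{near} otherwise. At far times \eqref{eq:far} applies with $d(J')\ge d(J_k)/2$.

\begin{definition}
A family of intervals is \emph{$\rho$-tame} if it covers each point of $\R/\Z$ at most $O(1)$ times, and its members satisfy $|J|\lesssim\rho^{2/5}(\rho+d(J))^{3/5}$.
\end{definition}

\begin{lemma}\label{lem:tame}
For a $\rho$-tame family and any fixed $c>0$,
\[
\sum|J|\lesssim1,\qquad \sum_{d(J)\ge c|J|}\delta\,d(J)^{\beta-3}|J|^4\lesssim E(\rho),\qquad \sum_{d(J)<c|J|}|J|\lesssim\rho .
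\]
\end{lemma}

\begin{proof}
The first bound is clear. The second sum is at most a constant times
\[
\delta\int_0^\infty x^{\beta-3}\min\bigl(x,\rho^{2/5}x^{3/5}\bigr)^3\dd x\lesssim E(\rho).
\]
In the third sum each interval has length $O(\rho)$, and there are $O(1)$ intervals in each dyadic range of lengths.
\end{proof}

Suppose now that the $J_k$ form a $\rho$-tame family, with $\delta^2\le\rho\le1$. Then the far times contribute $O(\beta E(\rho))$ to $\sum|e_k(\tau)|$, and the near times contribute $O(E(\rho))$. For two leaves with $\xi\le\xi^*$,
\begin{equation}\label{eq:pairsum}
\sum|e_k(\tau')-e_k(\tau)|\lesssim E(\rho)\,\xi^*+\delta^{20}+\delta\sum_{k\ \mathrm{near}}|J_k|\,\bigl|\varphi(x'(k))-\varphi(x(k))\bigr| .
\end{equation}

\section{A priori bounds down to the critical scale}\label{sec:apriori}

\subsection{The critical scale}
For $0<\rho\le\frac14$, let $N(\rho)\le\infty$ be the first $k\ge1$ such that $g^k(I_\rho)$ meets $I_\rho+\Z$. Choose $t_\pm>0$, with $t_-+t_+=N(\rho)$, such that the strip of $I_\rho$ has the same resistance on $[-t_-,0]$ and on $[0,t_+]$. Call this resistance $\cR(\rho)$. If $N(\rho)=\infty$, the widths are summable and we put $t_\pm=\cR(\rho)=\infty$.

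The product $E(\rho)\cR(\rho)$ measures the strength of the singularity at scale $\rho$. Let $\kappa_*$ be a small absolute constant, to be fixed below.

\begin{lemma}\label{lem:r}
There is $r\in[\delta^2,\delta^{1/10}]$ such that $E(r)\cR(r)\ge\kappa_*$, and
\begin{equation}\label{eq:subcritical}
E(\rho)\cR(\rho)<\kappa_*\qquad\text{for }2r<\rho\le\tfrac14 .
\end{equation}
\end{lemma}

\begin{proof}
Let $w_k:=|g^k(I_\rho)|$. If $\rho=\delta^{1/(1-\beta)}$, then $E(\rho)=\rho^2$ and $w_1+w_{-1}=4\rho+f(\rho)-f(-\rho)\lesssim\rho$. One of $t_\pm$ is at least $\frac12$, so $E(\rho)\cR(\rho)\gtrsim1$.

For any $\rho$, the sequence $w_k\in(0,1)$ has second differences $O(\delta)$, hence first differences $O(\sqrt\delta)$. If $\rho\ge\delta^{1/10}$, it follows that $w_k\ge\rho$ for $|k|\le2/\rho$. Then $N(\rho)\le2/\rho$ and $E(\rho)\cR(\rho)\lesssim\delta\rho^{-2}\le\delta^{4/5}$.

Choose $r$ in the set $\{\rho:E(\rho)\cR(\rho)\ge\kappa_*\}$, larger than half of its supremum.
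\end{proof}

The goal of this section is the following bound.

\begin{proposition}\label{prop:apriori}
If $\kappa_*$ is small enough, the following holds. Let $J\subset I_r$ be an interval whose iterates $J_k$, $0\le k<N\le\infty$, are pairwise disjoint modulo $1$. Then
\[
|J_k|\lesssim r^{2/5}\bigl(r+d(J_k)\bigr)^{3/5}\qquad\text{for }|k|\le N .
\]
\end{proposition}

\subsection{Levels}
Let $\omega$ be the rotation number of $g$. Let $p_m/q_m$, $m\ge-1$, be its convergents, with $(q_{-1},p_{-1})=(0,1)$, and put $\alpha_m:=|q_m\omega-p_m|$. If $\omega\in\mathbb Q\setminus\Z$, we use the expansion whose last partial quotient is at least $2$. Put
\[
T_mx:=x(\cdot+q_m)-p_m,\qquad y_m(x,t):=|T_mx(t)-x(t)|,\qquad r_m:=y_m(0,0).
\]
An \emph{$m$-domain} is the strip between a leaf $x$ and $T_mx$. A leaf is \emph{within $j$ $m$-domains} of $x$ if it lies between $T_m^{-j}x$ and $T_m^jx$.

The translation by $(k,p)$ moves every leaf upwards when $k\omega-p>0$. So the usual properties of convergents give the following facts when $\alpha_m>0$. Here $q_m':=\max(q_m,q_{m+1}-q_m)$.
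\begin{enumerate}[label=(C\arabic*)]
\item At $q_{m+1}$ consecutive integer times, a strip of $j$ consecutive $m$-domains covers each point of $\R/\Z$ at most $j+1$ times.
\item For any leaves $x$ and $z$, the leaf $z$ is within two $m$-domains of a translate $x(\cdot+k)-p$ with $0\le k<q_{m+1}$.
\item $T_{m+1}x$ is within one $m$-domain of $x$.
\item If $I_\rho$ contains no $m$-domain at time $0$, then $N(\rho)\ge q_m'$.
\end{enumerate}
For (C4), note that if $0<k<q_m'$, then $|k\omega-p|>\alpha_m$ unless $(k,p)=(q_m,p_m)$.

\begin{lemma}\label{lem:uniform}
Let $\alpha_m>0$. Let $Y(x,t)\ge y_m(x,t)$ be continuous, with $Y(x(\cdot+k)-p,t)=Y(x,t+k)$. Suppose that $Y(z,t)\le4Y(x,t)$ whenever $z$ is within one $m$-domain of $x$. Then there is a number $R_Y$ such that
\[
\int_WY(x,t)^{-2}\dd t\asymp R_Y\qquad\text{for all leaves $x$ and all windows with }q_m'\le|W|\le q_{m+1}.
\]
If $I_\rho$ contains no $m$-domain and lies within one $m$-domain of $0$, then $\cR(\rho)\gtrsim R_Y$.
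\end{lemma}

\begin{proof}
By the hypothesis and (C3), shifting $t$ by $q_m$ or by $q_{m+1}$ changes $Y$ by a bounded factor. A window of length $q_m'$ and its shift by $q_m$ cover a window of length $q_{m+1}$. So, for the leaf $0$, the integrals are comparable for all windows at distance $O(q_{m+1})$ from the origin. The general case reduces to this one by a translation and (C2).

For the last claim, the strip of $I_\rho$ has width $O(Y(0,t))$, and $N(\rho)\ge q_m'$ by (C4).
\end{proof}

Let $\Lambda_0$ be a large constant, and let $\Gamma_m$ be the least number such that
\[
y_m(x,0)\le\Gamma_m\,r_m^{2/5}\max(r_m,\|x\|)^{3/5}\qquad\text{for all }x .
\]
We call the level $m$ \emph{regular} if $\alpha_m>0$, $r_m\ge\Lambda_0r$, $\Gamma_m\le6$, and Lemma \ref{lem:uniform} applies to $Y=y_m$. The level $-1$ is regular, because $y_{-1}\equiv1$.

\subsection{Proof of Proposition \ref{prop:apriori}}
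Suppose that all levels up to $m$ are regular. We show that either the proposition holds or the level $m+1$ is regular. The implicit constants do not depend on $\Lambda_0$ or $\kappa_*$, except in the first case of Step 5. We choose $\Lambda_0$ large first, and then $\kappa_*$ small. Put
\[
\Delta:=r_m,\quad q:=q_{m+1},\quad S:=T_{m+1},\quad \bar R:=R_{y_m},\quad u:=\frac{y_{m+1}}{y_m},\quad \varrho:=\frac{r_{m+1}}{r_m},
\]
\[
\kappa:=E(\Delta)\bar R,\qquad \varsigma:=\kappa^{1/(1-\beta)},\qquad \eta:=\kappa^{1/6}.
\]
A \emph{period} is a window of length $q$. Unless stated otherwise, a domain is an $m$-domain.

\medskip
\noindent{\bf Step 1: the level is subcritical.}
Lemma \ref{lem:uniform} applies with $\rho=\Delta/10$, so \eqref{eq:subcritical} gives $\kappa\lesssim\kappa_*$. Since $\bar R\gtrsim1$ and $\Delta\ge\delta^2$, we also have $\varsigma\ge\delta^5$.

Consider a strip of $O(1)$ consecutive domains. Over each period it has resistance $\asymp\bar R$, and by (C1) and regularity its intervals form a $\Delta$-tame family. Apply Lemma \ref{lem:virial} with outer windows of $\kappa^{-1/2}$ periods. This gives $\int M^2\dd R\lesssim\sqrt\kappa/\bar R$ on any window of at most $\kappa^{-1/2}$ periods.

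Therefore Lemma \ref{lem:affine}(a) applies to every leaf of the strip, on any window of $O(n)$ periods with $1\le n\le c\kappa^{-1/2}$, with
\begin{equation}\label{eq:mu}
\mu\asymp(n\sqrt\kappa)^{1/2}.
\end{equation}

\medskip
\noindent{\bf Step 2: small distortion.}
Take $n\asymp\kappa^{-1/6}$ in \eqref{eq:mu}. We find that relative positions in the strip change by $O(\eta)$ over one period. In particular, at time $0$ the maps $T_m$ and $S$ are affine on the strip, up to $O(\eta)$ times its width. The same is then true of the function $y_m(\cdot,0)$.

Centre the strip at a maximum point $x$ of $y_m(\cdot,0)$. The affine approximation of $y_m(\cdot,0)$ must then be almost constant. So $y_m(z,t)=(1+O(\eta))y_m(x,t)$ for $z$ within four domains of $x$, first for $t=0$ and then for $0\le t\le q$. By (C2) and translation invariance, we obtain for all leaves and all times
\begin{equation}\label{eq:denjoy}
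y_m(z,t)=(1+O(\eta))\,y_m(x,t)\qquad\text{if $z$ is within $O(1)$ domains of $x$.}
\end{equation}

The map $S$ sends domains to domains, so by \eqref{eq:denjoy} its affine approximation has slope $1+O(\eta)$. Thus $u(\cdot,0)$ varies by $O(\eta)$ across the strip. Also $u(x,\cdot)$ varies by $O(\eta)$ over a period. By (C2) again,
\begin{equation}\label{eq:ratio}
u(x,0)=\varrho+O(\eta)\quad\text{for all }x,\qquad\text{and}\qquad\varrho\le1+O(\eta).
\end{equation}

\medskip
\noindent{\bf Step 3: Harnack inequalities.}
Work in the strip $U$ between $T_m^{-1}x$ and $T_mx$. Take two of its leaves with $\xi\le3\bar\xi$ over $O(1)$ periods. The sum \eqref{eq:pairsum} is then $O(E(\Delta)(\bar\xi+\bar\xi^\beta)+\delta^{20})$. So Corollary \ref{cor:harnack} applies as soon as $\bar\xi\ge C\varsigma$, and gives
\begin{equation}\label{eq:H1}
|\xi(t')-\xi(t)|\le\tfrac1{20}\bigl(\xi(t)+C\varsigma\bigr)\qquad\text{for }|t'-t|\le q .
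\end{equation}

Apply this to $I_\rho$ with $\rho=\varsigma\Delta$. Its relative width stays $O(\varsigma)$ for $|t|\le q$, and $N(\rho)\ge q_m'$. Hence $E(\rho)\cR(\rho)\gtrsim\kappa\varsigma^{\beta-1}=1$. By \eqref{eq:subcritical},
\begin{equation}\label{eq:varsigma}
\varsigma\Delta\le2r .
\end{equation}

Next apply \eqref{eq:H1} to the pair $x,Sx$, for which $\xi=\frac12(1+O(\eta))u$. For a suitable constant $C_1$, the quantity $u+C_1\varsigma$ changes by at most one tenth of its value over a period. Put $Y:=y_{m+1}+C_1\varsigma\,y_m$. Using \eqref{eq:denjoy}, we get
\begin{equation}\label{eq:Y}
Y(S^{\pm1}x,t)\le1.2\,Y(x,t),\qquad Y(z,t)\le4Y(x,t)\quad\text{for $z$ between $S^{-1}x$ and $Sx$}.
\end{equation}
The second inequality holds because the $(m+1)$-domain of $z$ is covered by that of $x$ and an adjacent one.

For the pair $x,Sx$ we also need a version over many periods. Put $u_0:=u(x,0)$. We claim that
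\begin{equation}\label{eq:H2}
\begin{gathered}
\text{if }\ u_0\ge\varsigma,\quad nu_0\le10,\quad n\sqrt\kappa\le c,\quad n\kappa(nu_0)^\beta\le cu_0,\\
\text{then }\ |u(x,t)-u_0|\le u_0/10\ \text{ for }|t|\le nq .
\end{gathered}
\end{equation}
Let $\bar\xi:=\xi(0)$, and suppose that $\xi\le3\bar\xi$ on a window of $O(n)$ periods around $0$. The corresponding leaves $S^ix$ stay within $O(1)$ domains of $x$. So one strip $U'$ of $O(1)$ domains contains all the corresponding strips $S^iU$.

Write the times as $k+iq$ with $0\le k<q$. If $k+iq$ is near for $U$, then $d(U'_k)\lesssim|U_k'|$. For fixed $k$, the intervals between $S^ix(k)$ and $S^{i+1}x(k)$ are consecutive, with total length $O(nu_0|U_k'|)$. So the sum over $i$ in \eqref{eq:pairsum} is controlled by the variation of $\varphi$ on one interval of that length. By Lemma \ref{lem:tame},
\[
\sum|e_k(\tau')-e_k(\tau)|\lesssim nE(\Delta)u_0+n\delta^{20}+E(\Delta)(nu_0)^\beta .
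\]
Multiplied by the resistance $O(n\bar R)$, this is $O(n^2\kappa u_0+\delta^{16}+n\kappa(nu_0)^\beta)$. So Corollary \ref{cor:harnack} gives \eqref{eq:H2}.

\medskip
\noindent{\bf Step 4: the size of the next domains.}
We claim that
\begin{equation}\label{eq:sharp}
u(x,0)\le3\varrho+C\bigl(\varsigma+\sqrt{\kappa\sigma^{1+\beta}}\bigr)\qquad\text{if }\|x\|\le\sigma\Delta\text{ and }\sigma\le3 .
\end{equation}
We may assume that $|x|\le\sigma\Delta$, and that $u_0$ exceeds a large multiple of $\varsigma+\sqrt{\kappa\sigma^{1+\beta}}$. Then \eqref{eq:H2} applies with $n=\lceil2\sigma/u_0\rceil+1$. The points $S^ix(0)$, $|i|\le n$, move monotonically in steps of length at least $0.8\,u_0\Delta$. So two consecutive ones enclose $0$. Both of them lie between $S^{-1}0$ and $S0$, and \eqref{eq:Y} gives $0.8\,u_0\Delta\le2.2\,Y(0,0)$. This proves \eqref{eq:sharp}.

By (C2), every leaf comes within $3\Delta$ of $\Z$ at some integer time in $(-q,0]$. So \eqref{eq:sharp} and \eqref{eq:H1} give
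\begin{equation}\label{eq:global}
u(x,0)\le4\varrho+C\sqrt\kappa\qquad\text{for all }x .
\end{equation}

Put $\bar r:=\max(r_{m+1},\Lambda_0r)$ and $\bar\varrho:=\bar r/\Delta$. By \eqref{eq:varsigma}, $\varsigma\le2\bar\varrho/\Lambda_0$. Recall that $\sqrt\kappa=\varsigma^{(1-\beta)/2}$ and that $(1-\beta)/2\ge9/20$. For large $\Lambda_0$, the bounds \eqref{eq:sharp} and \eqref{eq:global} become
\begin{equation}\label{eq:next}
y_{m+1}(x,0)\le
\begin{cases}
5\,\bar r^{2/5}\max(\bar r,\|x\|)^{3/5},&\|x\|\le\Delta,\\[2pt]
5\,\bar\varrho^{1/20}\,\Gamma_m\,\bar r^{2/5}\|x\|^{3/5},&\|x\|\ge\Delta .
\end{cases}
\end{equation}

\medskip
\noindent{\bf Step 5: conclusion.}
\emph{First case: $r_{m+1}<\Lambda_0r$.} We prove the proposition. By \eqref{eq:next}, $y_{m+1}(x,0)\lesssim r^{2/5}(r+\|x\|)^{3/5}$.

If $N>q$, then $J$ is disjoint from $SJ$. So $|J_k|$ is at most the value of $y_{m+1}$ at an endpoint of $J_k$, and the bound follows. If $N\le q$, then \eqref{eq:H1} and \eqref{eq:varsigma} give, for $|k|\le q$,
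\[
|g^k(I_r)|\lesssim\frac r\Delta\,y_m(0,k)\lesssim r^{2/5}\bigl(r+\|g^k(0)\|\bigr)^{3/5}.
\]
Since $\|g^k(0)\|\le d(J_k)+|g^k(I_r)|$, the bound follows again.

\smallskip
\emph{Second case: $r_{m+1}\ge\Lambda_0r$.} We show that the level $m+1$ is regular. Let $\rho:=r_{m+1}/20>2r$. By \eqref{eq:varsigma}, $C_1\varsigma\Delta\le r_{m+1}/100$. So \eqref{eq:Y} shows that $I_\rho$ lies between $S^{-1}0$ and $S0$, and that it contains no $(m+1)$-domain.

Suppose that $\alpha_{m+1}=0$. Then $I_\rho$ lies in a gap of the fixed point set of $S$. Its images under the powers of $S$ are disjoint, and every other translation moves it to a different gap. So $N(\rho)=\infty$, contradicting \eqref{eq:subcritical}. Hence $\alpha_{m+1}>0$.

Now Lemma \ref{lem:uniform} applies to $Y$ at level $m+1$, and gives $E(\rho)R_Y\lesssim\kappa_*$. Suppose that $u\le C_1\varsigma$ somewhere. Then $Y\lesssim\varsigma y_m$ along that leaf for a whole period, so $R_Y\gtrsim\bar R/\varsigma^2$. This gives $E(\rho)R_Y\gtrsim(\varrho/\varsigma)^{1+\beta}\ge1$, which is impossible. Thus $y_{m+1}\ge Y/2$ everywhere. By \eqref{eq:Y}, adjacent $(m+1)$-domains have ratio at most $2.4$. So Lemma \ref{lem:uniform} applies to $y_{m+1}$.

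It remains to bound $\Gamma_{m+1}$. Write $\varrho_m$ for $\varrho$. By \eqref{eq:next} and \eqref{eq:ratio},
\[
\Gamma_{m+1}\le\max(5,\theta_m\Gamma_m),\qquad \theta_m:=\min\bigl(5\varrho_m^{1/20},\ (\varrho_m+C\eta)\varrho_m^{-2/5}\bigr).
\]
For small $\kappa_*$ we have $\theta_m\le1.01$ in all cases, and $\theta_m\le0.9$ if $\varrho_m\le\frac34$.

If $m\ge0$, the $(m-1)$-domain of $0$ contains the $(m+1)$-domain of $0$ and, next to it, an $m$-domain. By \eqref{eq:denjoy}, $\varrho_{m-1}(\varrho_m+1-O(\eta))\le1$. So one of $\varrho_{m-1},\varrho_m$ is at most $\frac34$. It follows that $\Gamma_0\le5$, and that $\Gamma_{m+1}\le\max(5.05,\,0.91\,\Gamma_{m-1})\le6$ for $m\ge0$. The level $m+1$ is therefore regular.

The same inequalities show that $r_m$ decreases geometrically along regular levels. So the first case eventually occurs. \qed

\section{Proof of the Non-existence Theorem}\label{sec:fan}

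From now on $\kappa_*$ is fixed, and $o(1)$ refers to the limit $\beta\to0$. Put
\[
E:=E(r),\qquad s:=\beta^2r,\qquad \theta:=\beta^{1/2},\qquad L:=\log(1/\beta).
\]
We have $r\le\beta^{10}$ and $(s/r)^\beta\to1$. So \eqref{eq:kick2} gives $r(f(s)-f(-s))\ge E/2$. It also gives
\begin{equation}\label{eq:log}
r\bigl(f(x')-f(x)\bigr)=\lambda\,\beta E\log\frac{x'}{x}+O(\delta^{20})\quad\text{with }\lambda\asymp1,\qquad s\le x<x'\lesssim r,
\end{equation}
and the symmetric statement to the left of $0$. In particular, the left-hand side is $O(\beta LE)$.

\subsection{Heuristic explanation of the mechanism}
At scale $r$, the kick looks like a jump at $0$ plus a logarithmic tail which is weaker by a factor $\beta$. The jump opens the leaves through the tiny interval $I_s$ into a \emph{fan} of width comparable to $r$. Each piece of the fan later returns to $I_s$, or becomes arbitrarily thin. In both cases it must be focused very precisely.

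A pure jump allows perfect focusing, as in the half-turn of \cite{Sor26}. The tail does not. We show that the fan must graze the singular point, once from each side. These two passes occupy a neighbourhood of $0$, so that all other passes are harmless. At a grazing pass the tail deflects the edge of the fan by $\beta E$ times a large logarithm. The other passes can correct only $O(\beta E)$.

\subsection{The opening of the fan}
In the next lemma, $R$ refers to the strip of $I_r$ and vanishes at time $0$. For $J\subset I_r$ we denote by $\xi_J$ the relative width of $J$ in that strip.

\begin{lemma}\label{lem:local}
There are $t_\pm>0$ with $t_-+t_+\le N(r)$, and $\ell\asymp1/E$, such that $[-t_-,t_+]$ is the window $|R|\le\ell$, and the following hold on it.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $J\subset I_\rho$ with $s\le\rho\le r$, then $\xi_J\lesssim\rho/r+E|R|$.
\item If $J=\pm[s,\theta r]$, then $\xi_J\asymp\theta$.
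\item After replacing $g$ by $g^{-1}$ if necessary, any partition of $I_s$ into at most three intervals has a member $B$ with $\xi_B\ge cER-\delta$ for $R\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from the window that defines $\cR(r)\ge\kappa_*/E$. At its interior integer times the iterates of $I_r$ are disjoint, hence $r$-tame by Proposition \ref{prop:apriori}. For $k\ne0$ they are at distance at least $r$ from $\Z$, so \eqref{eq:far} and the second sum of Lemma \ref{lem:tame} apply to them. The time $0$ contributes $O(E)$ to $\sum\chi$.

By Lemma \ref{lem:virial}, $\int M^2\dd R\lesssim E$ on $|R|\le\kappa_*/(2E)$. Take $\ell=c/E$ with $c$ small. Then Lemma \ref{lem:affine}(a) applies on $|R|\le100\ell$, with $\mu$ a small constant.

Let $J=[x,x']$. Lemma \ref{lem:affine}(b), applied between $0$ and $R$, gives
\[
\xi_J(R)=\xi_J(0)+\zeta^\pm R+O\Bigl(\mu\sup_{[0,R]}\xi_J+\delta^{16}\Bigr)\qquad(\pm R>0),
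\]
where $|\zeta^\pm|\lesssim E$ and $\zeta^+-\zeta^-=2r(f(x')-f(x))+O(E\xi_J(0))$. This proves (a). Part (b) follows from Corollary \ref{cor:harnack} and \eqref{eq:log}, because $\beta L=o(\theta)$.

For $J=I_s$ we have $\zeta^+-\zeta^-\ge E/2$. Reversing time changes neither $f$ nor $r$, so we may assume that $\zeta^+\ge E/4$. Since $\zeta^+$ is additive in $J$, some member of the partition has $\zeta^+\ge E/12$. This gives (c).
\end{proof}

Let $s\le\rho\le cr$, and integrate $\xi_J^{-2}$ over $0\le\pm R\le\rho/(rE)$. By (a), we obtain:
\begin{equation}\label{eq:pin}
\text{if }J_n\subset I_\rho+\Z,\text{ the strip of $J$ has resistance}\gtrsim\frac r{\rho E}\text{ on }[n-t_-,n]\text{ and on }[n,n+t_+].
\end{equation}
On the forward side, this resistance is accumulated by the time $R=\rho/(rE)$.

\subsection{Tiles}
For each of the points $\pm s$, mark its first backward iterate that falls in $(-s,s)$ modulo $1$, if there is one. The marked points cut $(-s,s)$ into at most three open intervals, which we call \emph{tiles}. For a tile $B$, let $n(B)\le\infty$ be the first positive time at which it meets $(-s,s)+\Z$.

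By construction, $B_{n(B)}\subset I_s+\Z$ when $n(B)$ is finite. The intervals $B_k$, for all tiles $B$ and all $0\le k<n(B)$, are pairwise disjoint modulo $1$. They form an $r$-tame family by Proposition \ref{prop:apriori}.

Let $J$ be a subinterval of a tile $B$, and put $n:=n(B)\ge N(r)$ and $X(J):=\sum_{0<k<n}\chi(J_k)$. At near times $J_k$ lies within $O(r)$ of an integer and avoids $(-s,s)+\Z$. So \eqref{eq:log} and Lemma \ref{lem:tame} give
\begin{equation}\label{eq:X}
X(J)\lesssim\beta LE .
\end{equation}

Let $t_0\in(0,t_+)$ be the time at which $R=\epsilon\ell$ in Lemma \ref{lem:local}, where $\epsilon$ is a small constant fixed below. If $t_0\le t\le n-t_-$, then by \eqref{eq:pin} the strip of $J$ has resistance $\gtrsim\beta^{-2}/E$ on each of $(0,t)$ and $(t,n)$. This is also true when $n=\infty$. Hence a window $W\ni t$ of resistance at most $1/(\beta E)$ lies in $(0,n)$, and Lemma \ref{lem:virial} gives
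\begin{equation}\label{eq:inner}
\int_WM^2\dd R\lesssim X(J)+\beta^2E .
\end{equation}

From now on $B$ denotes the tile given by Lemma \ref{lem:local}(c). The positions of iterates are understood modulo $1$.

\begin{lemma}\label{lem:graze}
There are times $0<k_\pm<n(B)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $B_{k_-}\subset[-Cr,-s]$ and $|B_{k_-}|\ge cr$. Up to finitely many points, $[-cr,-C\theta r]$ is covered by intervals $B'_{k_-}$, where $B'$ is $B$ or a tile to its right, and $k_-<n(B')$.
\item $B_{k_+}\subset[s,Cr]$ and $|B_{k_+}|\ge cr$. Up to finitely many points, $[C\theta r,cr]$ is covered by intervals $B'_{k_+}$, where $B'$ is $B$ or a tile to its left, and $k_+<n(B')$.
\item Relative positions in the strip of $B$ change by $o(1)$ between $k_-$ and $k_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the strip of $B$. Let $\xi$ be the relative width of $V:=[s,\theta r]$, and put $H:=[\inf B,\theta r]$. By Lemma \ref{lem:local}, $\xi(t_+)\lesssim\theta$ and $\xi(t_0)\gtrsim\theta/\epsilon$. Fix $\epsilon$ so that $\xi(t_0)\ge2\xi(t_+)$. Then $\xi(t_0)\asymp\theta$, the window $[t_0,t_+]$ has resistance $\ell_1\asymp1/E$, and $|H_t|\le C_2|B_t|$ on this window for some constant $C_2$.

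Let $W$ be the window of resistance $4\ell_1$ that starts at $t_0$. Let $k\le\infty$ be the first positive integer at which $H_k$ meets $I_s+\Z$. Since $H\subset I_r$, we have $k\ge N(r)\ge t_-+t_+$.

Put $\Lambda:=10C_2$. Consider the largest initial part of $W\cap(-\infty,k]$ on which all the leaves of $H$ have $\tau\le\Lambda$. At its interior near times $j$, the interval $H_j$ lies within $O(r)$ of an integer and avoids $I_s+\Z$. So $\sum|e_j(\tau)|\lesssim\beta LE$ for these leaves, by \eqref{eq:log}. By \eqref{eq:X} and \eqref{eq:inner}, Lemma \ref{lem:affine}(a) applies with $\mu\asymp\sqrt{\beta L}$. The leaves are thus affine in $R$ up to $o(1)$, so they stay below $5C_2$. Hence the part under consideration is all of $W\cap(-\infty,k]$.

By Lemma \ref{lem:affine}(b) and $\beta L=o(\theta)$, the function $\xi$ is $O(\theta)$ there, and affine up to $o(\theta)$. It loses half of its initial value within resistance $\ell_1$, so it would be negative at the end of $W$. Therefore $k\in W$. In particular $k<n(B)$, and
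\[
|H_k|\lesssim|B_k|,\qquad |V_k|\lesssim\theta|B_k| .
\]

Now $H_k$ meets $I_s$, while $B_k$ avoids $(-s,s)$. So $B_k$ lies to the left of $-s$, and $d(B_k)\lesssim s+|B_k|$. Tameness gives $|B_k|\lesssim r$.

Suppose that $|B_k|\le cr$. Then $B_k\subset I_{Ccr}$, and by \eqref{eq:pin} the window $[k-t_-,k]\subset W$ has resistance $\gtrsim1/(cE)$. For small $c$ this exceeds $4\ell_1$. Hence $|B_k|\ge cr$.

The image of $[\inf B,s]$ at time $k$ has its left end below $-cr$, and its right end above $-s-|V_k|\ge-C\theta r$. The tiles in $[\inf B,s]$ have not returned before time $k$. Those that meet $[-cr,-C\theta r]$ at time $k$ do not return at time $k$ either. This proves (a) with $k_-:=k$, and (b) is symmetric.

For (c), apply Lemma \ref{lem:affine}(a) to the leaves of $B$, on a window of resistance $\beta^{-1/4}/E$ that contains $W$. There $\mu=o(1)$, and $\tau$ stays in $[0,1]$. So $\tau$ varies by $o(1)$ on $W$, which contains both $k_-$ and $k_+$.
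\end{proof}

\begin{lemma}\label{lem:isolated}
There are a tile $B'$, an interval $J\subset B'$ and a time $0<k<n(B')$ such that $J_k=[y_1,y_2]\subset[s,r]$ and
\[
a:=\frac{y_2}r\log\frac{y_2}{y_1}\longrightarrow\infty\qquad\text{as }\beta\to0 .
\]
At every other time $0<j<n(B')$, either $d(J_j)\gtrsim r$ or $J_j\subset I_{C\theta r}$.
\end{lemma}

\begin{proof}
Take $k:=k_+$, and assume $c\le1$. The tiles divide $[C\theta r,cr/2]$ into at most three pieces. Suppose that $a$ stayed bounded on all of them. Going through the pieces from right to left, we would find that $\log(1/\theta)$ is bounded. So $a\to\infty$ for one piece, which we shrink slightly to get a closed interval $J_k$.

Let $j\ne k$. The interval $B_j'$ is disjoint from the covering intervals of Lemma \ref{lem:graze}(a),(b), unless it is one of them. If it is not, it avoids both $[-cr,-C\theta r]$ and $[C\theta r,cr]$, which gives the alternative.

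If it is one of them, then $j=k_-$. In that case $B'$ lies neither to the left nor to the right of $B$, so $B'=B$. At time $k_+$ the interval $J$ is in the left half of $B$. By Lemma \ref{lem:graze}(c), we get $d(J_{k_-})\ge|B_{k_-}|/3\gtrsim r$.
\end{proof}

\subsection{The fan cannot refocus}

\begin{proof}[Proof of Theorem \ref{thm:kick}]
Take $J$, $k$ and $n:=n(B')$ from Lemma \ref{lem:isolated}. Since $J_k\subset I_r$, we have $t_+\le k\le n-t_-$. Let $G\subset J$ be the interval with $G_k=[y_2/2,y_2]$. We work in the strip of $G$, with $R=0$ at time $k$. A leaf of $J$ will be labelled by its position $y\in[y_1,y_2]$ at time $k$, where its coordinate is $\tau_0=2y/y_2-1$.

\medskip
\noindent{\bf Step 1: the other times are negligible.}
Let $0<j<n$ with $j\ne k$. If $d(J_j)\gtrsim r$, then $|J_j|\lesssim d(J_j)$, and we use \eqref{eq:far} with $J'=J_j$. The remaining intervals $J_j$ have total length $O(\theta r)$. By \eqref{eq:near} and \eqref{eq:log}, they contribute $O(\theta L\beta E)=o(\beta E)$. Hence
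\begin{equation}\label{eq:others}
\sum_{j\ne k}\chi(J_j)\lesssim\beta E,\qquad \sum_{j\ne k}|e_j(\tau)|\lesssim\beta E .
\end{equation}
The second bound holds for every leaf of $J$, as long as its coordinate $\tau$ stays bounded.

By \eqref{eq:log}, $\chi(G_k)\lesssim\beta E$, so $X(G)\lesssim\beta E$. In view of \eqref{eq:inner}, Lemma \ref{lem:affine}(a) applies with $\mu=o(1)$ on any window that starts or ends at time $k$ and has resistance $o(1/(\beta E))$.

\medskip
\noindent{\bf Step 2: the deflection.}
Let $P^-(y)$ and $P^+(y)$ be the momenta just before and just after time $k$. By \eqref{eq:log},
\begin{equation}\label{eq:deflection}
P^+(y)-P^-(y)=-\lambda\,\frac{y_2}r\,\beta E\log\frac{y_2}y+O(\beta E),\qquad\lambda\asymp1 .
\end{equation}
So one of $-P^+(y_1)$ and $P^-(y_1)$ is $\gtrsim a\beta E$. The two directions of time play the same role in what follows. We may therefore assume that $\Omega:=-P^+(y_1)\gtrsim a\beta E$.

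Since $a\to\infty$, Step 1 applies on windows of resistance $O(1/\Omega)$. On such a window after time $k$, a leaf of $J$ satisfies
\begin{equation}\label{eq:free}
\tau=\tau_0+P^+R+o(1),\qquad P=P^++o(\Omega),
\end{equation}
for as long as $\tau$ stays bounded. The analogous statement holds before time $k$.

For the leaf $y_1$ this gives $\tau=-1-\Omega R+o(1)$ for $0\le R\le6/\Omega$. All the other leaves of $J$ lie between this one and $\tau=1$. So \eqref{eq:free} holds for all of them on this window.

No leaf of $J$ can cross $\tau=1$, in either direction of time. Hence $P^+\le o(\Omega)$ and $P^-\ge-o(\Omega)$, uniformly in $y$.

\medskip
\noindent{\bf Step 3: a corner appears.}
If $y\ge y_2/a$, the jump \eqref{eq:deflection} is $O(\beta E\log a)=o(\Omega)$, so $P^+=o(\Omega)$. If $y\le y_2/a$, then $\tau_0=-1+o(1)$. By \eqref{eq:free}, at the time $t_*$ when $R=6/\Omega$, all the leaves of $J$ therefore satisfy
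\[
P=\frac\Omega6\,\min(\tau+1,0)+o(\Omega).
\]
At that time they fill an interval of $\tau$ whose endpoints are $-7+o(1)$ and $1$.

We now compute the functional $b$ of the strip of $J$ at time $t_*$. Let $\sigma\in[0,1]$ be the relative position in $J$. The velocity in the strip of $J$ is obtained from $\tau_R$ by subtracting its linear interpolant between the endpoints, and multiplying by the ratio of widths $8+o(1)$.

The term $MQ(\tau)$ of $\tau_R$ yields a multiple of $\sigma(1-\sigma)$, which does not contribute to $b$. Up to $o(\Omega)$, the term $P$ yields the tent function on $[0,1]$ with height $\Omega/4$ at $\sigma=3/4$. This tent has area $\Omega/8$ and centroid $7/12$. Hence
\[
b(t_*)=8\cdot\frac\Omega8\cdot\Bigl(\frac7{12}-\frac12\Bigr)+o(\Omega)=\frac\Omega{12}+o(\Omega)\gtrsim a\beta E .
\]

On the other hand, the strip of $J$ still has resistance $\gtrsim\beta^{-2}/E$ on $(t_*,n)$. So Lemma \ref{lem:virial} and \eqref{eq:others} give $b(t_*)\lesssim\beta E$. Since $a\to\infty$, this is a contradiction for small $\beta$.
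\end{proof}

\section{From the absence of invariant graphs to escaping orbits}\label{sec:escape}

We use the following form of the theorems of Birkhoff and Mather. It combines Proposition 4 and Theorems 5 and 6 of \cite{LC23}. As observed in \cite[Section 5.2]{Sor26}, the twist property of Section \ref{sec:map} suffices for them, with no differentiability.

\begin{theorem}[Le Calvez]\label{thm:LC}
Let $F$ be a homeomorphism of a closed annulus that is isotopic to the identity, has the twist property, and has no wandering open set.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $U$ be an invariant set that contains the upper boundary circle, misses the lower one, and is homeomorphic to $(\R/\Z)\times(0,1]$. Then the frontier of $U$ is a continuous graph.
\item If the two boundary circles are the only invariant graphs, then some interior orbit converges to the upper circle in forward time.
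\end{enumerate}
\end{theorem}

\begin{proof}[Proof of the Main Theorem]
Choose $D_0$ with $1/(D_0-1)\le\min(\beta_0,1/100)$. By Proposition \ref{prop:reduction} and Theorem \ref{thm:kick}, all the invariant graphs other than $C_\infty$ lie in some region $\{s\le s_0\}$. This proves (i). For (ii) we argue as in \cite[Section 5]{Sor26}.

Suppose first that $T$ has a wandering open set $W$. Its iterates are disjoint, so their intersections with any disk have finite total area. Since $T$ preserves area, almost every point of $W$ visits each disk only finitely often, and so escapes to infinity.

Suppose now that there is no wandering open set. The closed region below an invariant graph is invariant. Take the closure of the union of these regions, over all invariant graphs other than $C_\infty$. It is an invariant set of the form $\{s\le\psi(\vartheta)\}$, where $\psi\le s_0$ is upper semicontinuous.

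Its complement $U$ is exhausted by the regions above a decreasing sequence of continuous functions. So $U$ is homeomorphic to $(\R/\Z)\times(0,1]$, and $\psi$ is continuous by Theorem \ref{thm:LC}(a).

After a rescaling of the vertical segments, the restriction of $T$ to $\{s\ge\psi(\vartheta)\}$ satisfies the hypotheses of Theorem \ref{thm:LC}(b). So $s\to\infty$ along some forward orbit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The flat points of $x^D+y^D=1$ are $(\pm1,0)$ and $(0,\pm1)$. They have order $D$ and are permuted cyclically by the rotation through $\pi/2$. So this table belongs to $\cO_D$.

A curve with polar equation $1/G(\phi)$ has curvature equal to a positive multiple of $G+G''$. Any convex body can be approximated by such curves with $G$ a positive trigonometric polynomial and $G+G''>0$. Given such a $G$, put
\[
F_n:=(G+G'')\Bigl(1-\bigl(\tfrac{1+\cos\phi}2\bigr)^n\Bigr)^{(D-2)/2}(1+a_n\cos\phi+b_n\sin\phi).
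\]
The middle factor is bounded and tends to $1$ almost everywhere. So we can choose $a_n,b_n\to0$ such that $F_n$ has no first harmonics.

Then $G_n+G_n''=F_n$ has trigonometric polynomial solutions with $G_n\to G$ in $C^1$. For large $n$, the polar curve $1/G_n$ is a real-analytic algebraic oval. It has exactly one flat point, and this point has order $D$.
\end{proof}

\appendix

\section{Proof of the reduction to the kicked equation}\label{app:reduction}

We prove Proposition \ref{prop:reduction}. In this appendix the constants may depend on $K$.

Rotate $K$ so that $\bn(0)$ is the normal at a flat point. Let $\rho:=h+h''$ be the radius of curvature, and put $\psi(\theta):=\sgn(\theta)|\theta|^\beta$. Near the flat point, $\psi$ of the normal angle is a smooth local coordinate on $\partial K$. Hence, for small $\theta$,
\begin{equation}\label{eq:P}
P(\theta):=\int_0^\theta\rho=G(\psi(\theta)),\qquad G\in C^\infty,\quad G(0)=0,\quad G'(0)>0 .
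\end{equation}
In particular $\rho\lesssim|\theta|^{\beta-1}$ and $|\rho'|\lesssim|\theta|^{\beta-2}$.

\subsection{An exact equation}
For an orbit $(\vartheta_j,s_j)$, put $\theta_j:=\vartheta_j+j\pi$, so that $\theta_{j+1}-\theta_j=d_j\in(0,\pi)$. Put also
\[
h_j:=h(\cdot+j\pi),\qquad \rho_j:=\rho(\cdot+j\pi),\qquad p_j:=h_j\bn+h_j'\bt,
\]
and let $W:=h_0+h_1$ be the width of $K$. The definition of $T$ reads
\[
p_{j+1}(\theta_{j+1})+s_{j+1}\bt(\theta_{j+1})=-p_j(\theta_j)+s_j\bt(\theta_j).
\]
Take scalar products with $\bn(\theta_{j+1})$ and with $\bn(\theta_j)$, and use $p_j'=\rho_j\bt$. This gives two expressions for $s_j$:
\[
s_j=\frac{W(\theta_{j+1})}{\sin d_j}-\int_{\theta_j}^{\theta_{j+1}}\frac{\sin(\theta_{j+1}-u)}{\sin d_j}\rho_j\dd u
=\frac{W(\theta_{j-1})}{\sin d_{j-1}}-\int_{\theta_{j-1}}^{\theta_j}\frac{\sin(u-\theta_{j-1})}{\sin d_{j-1}}\rho_j\dd u .
\]
Define $H_j:=W(\theta_j)W(\theta_{j+1})/\sin d_j$. For large $s_j$ it equals $s_jW(\theta_j)+O(1)$, and
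\begin{equation}\label{eq:exact}
H_j-H_{j-1}=W(\theta_j)\left[\int_{\theta_j}^{\theta_{j+1}}\frac{\sin(\theta_{j+1}-u)}{\sin d_j}\rho_j\dd u-\int_{\theta_{j-1}}^{\theta_j}\frac{\sin(u-\theta_{j-1})}{\sin d_{j-1}}\rho_j\dd u\right].
\end{equation}

If $|\cG|$ is even, put $\nu:=1$ and $\theta_*:=2\pi/|\cG|$. If $|\cG|$ is odd, put $\nu:=2$ and $\theta_*:=\pi/|\cG|$. In both cases $W$ is $\theta_*$-periodic, and $\rho_j$ is singular exactly at the points $m\theta_*$ with $m\equiv j\pmod\nu$.

\subsection{Orbits near infinity}
Suppose that $H_0=1/\varepsilon+O(1)$ with $\varepsilon$ small, and follow the orbit while $\theta_j-\theta_0$ stays bounded. Since $\rho$ is integrable, \eqref{eq:exact} gives $H_j=1/\varepsilon+O(1)$. Since $W$ is $C^1$, it follows that
\[
d_j=\varepsilon W(\theta_j)^2+O(\varepsilon^2),\qquad d_j-d_{j-1}=O(\varepsilon^2).
\]
The two weights in \eqref{eq:exact} have integrals $\tan(d_j/2)$ and $\tan(d_{j-1}/2)$. Using the bounds on $\rho$ and $\rho'$, we get
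\begin{equation}\label{eq:increments}
|H_j-H_{j-1}|\lesssim\varepsilon^\beta\bigl(1+\dist(\theta_j,\theta_*\Z)/\varepsilon\bigr)^{\beta-2}.
\end{equation}

Let $\Theta(\theta):=\int_0^\theta W^{-2}$. As a function of $\Theta(\theta)$, the quantity $\sin(\theta-\theta_j)/(W(\theta_j)W(\theta))$ has derivative
\[
1-\frac1{W(\theta_j)}\int_{\theta_j}^\theta(\rho_0+\rho_1)(u)\sin(u-\theta_j)\dd u .
\]
Therefore
\begin{equation}\label{eq:phase}
\Theta(\theta_{j+1})-\Theta(\theta_j)=\frac1{H_j}+O\Bigl(\varepsilon^2\int_{\theta_j}^{\theta_{j+1}}(\rho_0+\rho_1)\Bigr).
\end{equation}
In particular, $\theta_j$ advances by $2\pi$ in $\Theta(2\pi)/\varepsilon+O(1)$ steps.

\subsection{Invariant graphs near infinity}
Let $\Gamma\ne C_\infty$ be an invariant graph. The map $T$ induces on it an orientation-preserving circle homeomorphism, with lift $\gamma(\vartheta)=\vartheta-\pi+d$.

Take two points of $\Gamma$ with large finite $s$, and let $\theta_j$ and $\theta_j'$ describe their orbits. Shift the first orbit by an even number of steps, within one turn, so that $\theta_0\le\theta_0'<\theta_2$. Monotonicity of $\gamma$ gives $\theta_j\le\theta_j'\le\theta_{j+2}$ for all $j$. So the two orbits need the same number of steps for a turn, up to $O(1)$. Hence their values of $H$ differ by $O(1)$.

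Since $\Gamma$ is connected, it follows that if $\Gamma$ reaches far enough, then it misses $C_\infty$ and $H=1/\varepsilon+O(1)$ on all of it. Under the hypothesis of the proposition, this happens with arbitrarily small $\varepsilon$.

The upper envelope of the images of $\Gamma$ under $\cG$ is again an invariant graph, because it bounds a union of invariant regions (compare \cite[Section 3.2]{Sor26}). So we may assume that $\gamma$ commutes with the translation by $2\pi/|\cG|$.

\subsection{The homeomorphism $g$}
The homeomorphisms $A:=\gamma^\nu+\nu\pi$ and $B:=\gamma+\pi-\theta_*$ commute, and $A>\id$. For an orbit on $\Gamma$ and $j\equiv m\pmod\nu$, we have
\begin{equation}\label{eq:AB}
\theta_j-m\theta_*=A^{(j-m)/\nu}B^m(\theta_0).
\end{equation}
Put $d:=\varepsilon W(0)^2$, and let $\mathcal I:=[-\nu d/2,\,A(-\nu d/2))$. This is a fundamental domain of $A$, of length $\nu d+O(\varepsilon^2)$. Define a homeomorphism $Z$ of $\R$ by $Z(\theta):=\theta/|\mathcal I|$ on $\mathcal I$ and by $Z\circ A=Z+1$. Put $g:=Z\circ B\circ Z^{-1}$. It is increasing and commutes with the translation by $1$.

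Let $\theta_0\in\mathcal I$ and $x:=Z(\theta_0)$. For $|m|\le1$, let $j_m\equiv m\pmod\nu$ be the index with $\theta_{j_m}-m\theta_*\in\mathcal I$, and put $x_m:=Z(\theta_{j_m}-m\theta_*)$. Then
\[
\Theta(\theta_{j_m})=m\Theta(\theta_*)+\nu\varepsilon x_m+O(\varepsilon^2),\qquad g^m(x)=x_m-\frac{j_m-m}\nu,
\]
where the second identity comes from \eqref{eq:AB}.

For $m=-1,0$, let $H^{(m)}$ be the value of $H_j$ when $\theta_j$ is nearest to $(m+\frac12)\theta_*$. By \eqref{eq:increments}, the sum of $|H_j-H^{(m)}|$ over $j_m\le j<j_{m+1}$ is $O(1)$. Summing \eqref{eq:phase} over the same range gives
\[
j_{m+1}-j_m=\Theta(\theta_*)H^{(m)}+\nu(x_{m+1}-x_m)+O(\varepsilon).
\]
Hence $g^{m+1}(x)-g^m(x)=(1-\Theta(\theta_*)H^{(m)})/\nu+O(\varepsilon)$, and
\begin{equation}\label{eq:second}
g(x)+g^{-1}(x)-2x=-\frac{\Theta(\theta_*)}\nu\bigl(H^{(0)}-H^{(-1)}\bigr)+O(\varepsilon).
\end{equation}

\subsection{The kick}
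We evaluate $H^{(0)}-H^{(-1)}$ by summing \eqref{eq:exact}. Let $k:=\lceil\varepsilon^{-1/4}\rceil$. By \eqref{eq:increments}, the terms with $|j|>\nu k$ contribute $O(\varepsilon^\beta k^{\beta-1})=O(\varepsilon^{1/4})$. Among the other terms, those with $j\not\equiv0\pmod\nu$ are $O(\varepsilon^2)$ each, because $\rho_j$ is smooth near $0$.

Let $j=\nu i$ with $|i|\le k$. Replace the weights in \eqref{eq:exact} by linear ones, at a cost $O(\varepsilon^2)$, and integrate by parts. The bracket becomes the mean of $P$ on $[\theta_j,\theta_{j+1}]$, plus its mean on $[\theta_{j-1},\theta_j]$, minus $2P(\theta_j)$.

The three angles differ from $\nu d(x+i)$ and $\nu d(x+i)\pm d$ by $O(\varepsilon^2k^2)$. Replacing them by these values changes the term by $O(\varepsilon k^2)$. For the means, this holds because $P$ is bounded. For $P(\theta_j)$ it holds because $|\theta P'(\theta)|\lesssim1$, since $|\theta_j|\gtrsim\varepsilon$ for $i\ne0$, while $\theta_0=\nu d\,x\,(1+O(\varepsilon))$. Replacing $W(\theta_j)$ by $W(0)$ costs $O(\varepsilon k)$.

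Define
\[
\cA v(x):=v(x)-\frac\nu2\int_{-1/\nu}^{1/\nu}v(x+t)\dd t .
\]
With $c_0:=2W(0)\Theta(\theta_*)/\nu>0$, equation \eqref{eq:second} becomes
\[
g(x)+g^{-1}(x)-2x=c_0\sum_{|i|\le k}\cA\bigl[P(\nu d\,\cdot)\bigr](x+i)+O(\varepsilon^{1/4}).
\]

Expand $G$ in \eqref{eq:P} to order $20$. The remainder of $P$ is $O(|\theta|^{21\beta})$, and its second derivative is $O(|\theta|^{21\beta-2})$. So it contributes $O(\varepsilon^{21\beta})$. The term $\psi^l$ gives the convergent periodic series
\[
\varphi_l(x):=\sum_{i\in\Z}\cA[\psi^l](x+i)=\lim_{n\to\infty}\Bigl(\sum_{|i|\le n}\psi^l(x+i)-\int_{x-n-1/2}^{x+n+1/2}\psi^l\Bigr),
\]
with a coefficient $O(\varepsilon^{l\beta})$. Restoring the terms with $|i|>k$ costs $O(\varepsilon^{1/4})$.

Put $\delta:=c_0G'(0)(\nu d)^\beta\asymp\varepsilon^\beta$. Since $\beta\le1/100$, we obtain
\[
g+g^{-1}-2\,\id=\delta\varphi+O(\delta^{21}),\qquad \varphi=\varphi_1+\sum_{l=2}^{20}c_l\,\delta^{l-1}\varphi_l,
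\]
where the constants $c_l$ depend only on $K$. This holds for $x\in Z(\mathcal I)$, and hence for all $x$ by periodicity. So \eqref{eq:g} holds for small $\varepsilon$.

It remains to check that $\varphi$ is a $\beta$-kick. Comparing the sum with the integral gives $|\varphi_1'(x)-\beta|x|^{\beta-1}|\le3$ for $0<|x|\le\frac12$. Moreover,
\[
|\varphi_1'''(x)|\le2\beta\sum_{i\in\Z}|x+i|^{\beta-3}\le7\beta\|x\|^{\beta-3}.
\]
For $|x|\le\beta^2$ we have $\beta|x|^{\beta-1}\ge90$. So $\varphi_1$ satisfies \eqref{eq:kick1} and \eqref{eq:kick2} with room to spare.

Finally, for $l\ge2$ we have $|\varphi_l'|\lesssim\|x\|^{\beta-1}$ and $|\varphi_l'''|\lesssim\|x\|^{\beta-3}$, and these terms carry a factor $O(\delta)$. Hence $\varphi$ is a $\beta$-kick for small $\varepsilon$. \qed

\end{document}
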